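\documentclass[a4paper,oneside,leqno,10pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\arabic*),itemsep=2pt}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theequation}{\arabic{equation}}

\newcommand{\R}{\mathbf R}
\newcommand{\B}{\mathbf B}
\newcommand{\U}{\mathbf U}
\newcommand{\G}{\mathbf G}
\newcommand{\HM}{\mathscr H}
\newcommand{\LM}{\mathscr L}
\newcommand{\cnt}[1]{\mathscr C^{#1}}
\newcommand{\test}{\mathscr C^\infty_c}
\newcommand{\mcv}{\mathbf h_F}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\ve}{\varepsilon}
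\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ap}{ap}
\DeclareMathOperator{\dv}{div}

\title{Second Order Rectifiability, Perpendicularity and Locality\\
for Varifolds with Locally Bounded\\ Anisotropic First Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $F$ be the integrand of a uniformly convex $\cnt2$-norm on $\R^{n+1}$, and let $V$ be an
integral $n$-varifold whose first variation with respect to $F$ is a Radon measure. We prove that
$V$ is rectifiable of class $\cnt2$. We also prove that almost everywhere, whatever the density, the
mean $F$-curvature of $V$ is normal and equals that of the covering hypersurfaces. The same holds in
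every codimension for $\cnt{2,1}$ integrands satisfying the quadratic exposed condition. Integrality
can be replaced by a lower density bound; the tangential part of the mean curvature is then the
logarithmic derivative of the density.
\end{abstract}

\paragraph*{\small MSC-classes 2020:} 49Q20, 49Q15, 35J47

\section{Introduction}

Consider an integral varifold whose first variation with respect to area is a Radon measure. Brakke
\cite[5.8]{Bra} showed that its mean curvature is perpendicular to its tangent planes. Menne
\cite{Men}, following Sch\"atzle \cite{Sch04,Sch09} and Ambrosio--Masnou \cite{AM}, showed that it
is covered by countably many $\cnt2$ submanifolds and that its mean curvature agrees with theirs
almost everywhere. The last property is called \emph{locality}.

Kolasi\'nski and Santilli \cite{KS25,KS26} proved anisotropic versions of these theorems in
codimension one. The main theorem of \cite{KS26} assumes that the norm is of class $\cnt3$, that the
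mean curvature is bounded and there is no singular part, and that $\HM^n$ restricted to the support
is absolutely continuous with respect to the weight. It gives perpendicularity and locality on the
set of density one, and the points of higher density are left as an open problem. We solve this
problem and remove the other restrictions.

\begin{theorem}\label{main:hyp}
Suppose $F$ is the integrand of a uniformly convex $\cnt2$-norm on $\R^{n+1}$,
$\Omega\subseteq\R^{n+1}$ is open, $V$ is an integral $n$-varifold in $\Omega$, and $\|\delta_FV\|$
is a Radon measure.

Then countably many $\cnt2$-hypersurfaces cover $\|V\|$ almost all of $\Omega$, and every embedded
$\cnt2$-hypersurface $M\subseteq\Omega$ satisfies
\[
 \mcv(V,a)=\mcv(M,a)\in\Nor(M,a)\quad\text{for $\|V\|$ almost all $a\in M$}.
\]
\end{theorem}

This is a special case of a theorem in arbitrary codimension. To an integrand $F$ on $\G(m,k)$ and a
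plane $T$ one associates a projection $P_T$ onto $T$, in general oblique; see \ref{mr:P}. Following
Jakimiuk, Kolasi\'nski and Le\'sniak \cite{JKL}, we say that $F$ satisfies the \emph{quadratic
exposed condition} if there is $c>0$ such that for each $T$ some $N_T\in\End(\R^m)$ satisfies
\begin{equation}\tag{QEC}\label{qec}
 \|N_T\|\le1,\qquad N_T|T=0,\qquad \tr(P_SN_T)\ge c\|S-T\|^2\quad\text{for all $S\in\G(m,k)$}.
\end{equation}
It holds for uniformly convex norms in codimension one. It also holds under the uniform scalar
atomic condition of De Rosa and Tione \cite{DT}, in particular for all integrands $\cnt2$-close to
area. Further examples are given in \cite{DFT}.

\begin{theorem}\label{main}
Suppose $1\le k<m$, $F:\G(m,k)\to(0,\infty)$ is of class $\cnt2$ and satisfies \eqref{qec},
$\Omega\subseteq\R^m$ is open, $V$ is a rectifiable $k$-varifold in $\Omega$ with density
$\theta\ge1$ almost everywhere, and $\|\delta_FV\|$ is a Radon measure. Let $\tau(x)$ be the
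approximate tangent plane of $V$ at $x$. Then the following statements hold.
\begin{enumerate}
\item For $\|V\|$ almost all $a$,
\[
 \lim_{r\to0^+}r^{-k-1}\int_{\B(a,r)}\Bigl(r^{-2}\dist(x-a,\tau(a))^2+\|\tau(x)-\tau(a)\|^2\Bigr)\ud\|V\|(x)=0 .
\]
\item For $\|V\|$ almost all $a$, the function $\theta$ is $(\|V\|,k)$ approximately differentiable
at $a$, and
\[
 \mcv(V,a)\bullet\xi=\ap\D(\log\theta)(a)\,\xi\quad\text{for $\xi\in\tau(a)$}.
\]
If $V$ is integral, then $\mcv(V,a)\perp\tau(a)$ for $\|V\|$ almost all $a$.
\item Assume in addition that $k=m-1$ or that $F$ is of class $\cnt{2,1}$. Then countably many
$k$-dimensional $\cnt2$ submanifolds cover $\|V\|$ almost all of $\Omega$. For every $k$-dimensional
$\cnt2$ submanifold $M\subseteq\Omega$ and $\|V\|$ almost all $a\in M$,
\[
 \mcv(V,a)\bullet u=\mcv(M,a)\bullet u+\ap\D(\log\theta)(a)\bigl(P_{\tau(a)}u\bigr)\quad\text{for $u\in\R^m$}.
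\]
If $V$ is integral, the last term vanishes.
\end{enumerate}
\end{theorem}

We use one deep recent result, the anisotropic Michael--Simon inequality of De Philippis, Gennaioli,
Pigati and Rindler \cite{DGPR}. Earlier cases are due to De Philippis and Pigati \cite{DP} and to
Firester and Tsiamis \cite{FT}, who already cover convex norms in codimension one. These inequalities
make the absolute continuity hypothesis of \cite{KS26} redundant. They also led De Rosa, Firester and
Tsiamis \cite{DFT} to an Allard theorem under \eqref{qec}. That theorem concerns points of density
one and mean curvature in $\mathbf L_p$ with $p>k$; we need neither assumption.

For real multiplicities, the rectifiability in \ref{main}(3) appears to be new even for the area
integrand. Santilli \cite{San21} proved it for bounded mean curvature. In \cite{San26} he takes it as
a hypothesis and proves locality of the normal part of the isotropic mean curvature together with an
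isoperimetric inequality. By \ref{main}(3) that hypothesis is always satisfied. Compare also the
question on the mean curvature of such varifolds in the introduction of \cite{MS}.

The obstacle at higher density identified in \cite[5.4]{KS26} is the size of the exceptional set in
the Lipschitz approximation. We use no Lipschitz approximation. We keep the idea of \cite{KS26} of
projecting along $\ker P_T$, and we sum the densities over each fibre. At scale $r$ this sum is,
up to $o(r)$ in measure, an affine function whose slope is given by the tangential mean curvature. An
integer valued function with this property has slope zero. The tool is a variant of Allard's strong
constancy lemma \cite{All86}. The same lemma, together with the Michael--Simon inequality, gives
\ref{main}(1), which is the analogue of \cite[5.7]{Bra}.

For \ref{main}(3) we approximate $V$ at all small scales by solutions of elliptic systems and glue
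these on a Whitney cover. This plan goes back to Calder\'on and Zygmund \cite{CZ} and, for varifolds,
to Menne \cite{Men}. Here the systems are linear and the approximation is only in the sense of
distributions, so the sheets of $V$ never have to be separated. The glued functions are bounded in
$W^{2,2}$, and their limit yields rectifiability and locality together.

Locality is false without a lower density bound; see \ref{rem:example}. We do not know whether
\ref{main}(3) holds in codimension greater than one when $F$ is merely of class $\cnt2$. As in the
main theorem of \cite{KS26}, all integrands are independent of the space variable.

\section{Preliminaries}

\subsection*{Notation}

\begin{miniremark}
We follow \cite{Fed} and \cite{All72}. Closed and open balls are $\B(a,r)$ and $\U(a,r)$. We write
$\B_r$, $\U_r$ for balls about $0$ in $\R^m$ and $\B^k_r$, $\U^k_r$ for those in $\R^k$. For planes
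$S$ and $T$, $\|S-T\|$ is the distance of their orthogonal projections.

Points are written $x=(x',x'')\in\R^k\times\R^{m-k}$. We identify $\R^{m-k}$ with
$\{0\}\times\R^{m-k}$, and $X\in\Hom(\R^k,\R^{m-k})$ with the endomorphism $x\mapsto(0,Xx')$. For an
affine map $\ell:\R^k\to\R^{m-k}$ we set $\|\ell\|=|\ell(0)|+\|\D\ell\|$. From now on $F$, $V$,
$\theta$ and $\tau$ are as in \ref{main}.
\end{miniremark}

\subsection*{Varifolds and their mean curvature}

\begin{miniremark}\label{mr:P}
Let $T_\natural$ be the orthogonal projection onto $T$. Define $B_F(T)\in\End(\R^m)$ by
\[
 B_F(T)\bullet X=\tfrac{\mathrm d}{\mathrm dt}\big|_{t=0}F\bigl((1+tX)[T]\bigr)\,
 \bigl|{\textstyle\bigwedge_k}((1+tX)T_\natural)\bigr|,
\]
and put $P_T=B_F(T)^*/F(T)$ and $Q_T=1-P_T$. Then $P_T$ is a projection with image $T$; see
\cite[2.18]{KS26}. The map $T\mapsto P_T$ is of class $\cnt1$, and of class $\cnt{1,1}$ if $F$ is of
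class $\cnt{2,1}$.

We choose $\theta$ to be a Borel function which is at least $1$ on a countably rectifiable set and
zero elsewhere, and which is integer valued if $V$ is integral. Put
\[
 \mu=F(\tau)\|V\|,\qquad\lambda=\|\delta_FV\|,\qquad\text{so that}\qquad
 \delta_FV(g)=\int\tr(P_{\tau(x)}\D g(x))\ud\mu(x).
\]
We regard $\delta_FV$ as a vector valued measure. As in \cite{KS26}, $h=\mcv(V,\cdot)$ is defined by
requiring that $\delta_FV+h\mu$ be singular with respect to $\mu$.

If $M$ is a $\cnt2$ submanifold and $u\in\R^m$, then $F(\tau)P_\tau u$ is a $\cnt1$ tangent field on
$M$. By the divergence theorem, the unit density varifold of $M$ has locally no singular first
variation, and its mean curvature is the continuous function $\mcv(M,\cdot)$ given by
$\mcv(M,\cdot)\bullet u=F(\tau)^{-1}\dv_M(F(\tau)P_\tau u)$.
\end{miniremark}

\begin{miniremark}\label{mr:norm}
The integrand of a norm $\phi$ on $\R^{n+1}$ is $F(\nu^\perp)=\phi(\nu)$ for $|\nu|=1$. In this case
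$Q_{\nu^\perp}u=(u\bullet\nu)\nabla\phi(\nu)/\phi(\nu)$. For $T=\nu^\perp$ and $S=\eta^\perp$ with
unit vectors $\nu,\eta$, we obtain
\[
 \tr(P_SQ_T)=1-\frac{\eta\bullet\nabla\phi(\nu)}{\phi(\eta)}\cdot\frac{\nu\bullet\nabla\phi(\eta)}{\phi(\nu)} .
\]
If $\phi$ is uniformly convex and of class $\cnt2$, each quotient has absolute value at most
$1-c\|S-T\|^2$. So \eqref{qec} holds with $N_T$ a multiple of $Q_T$; cf.\ \cite[3.2]{KS26}.
\end{miniremark}

\begin{lemma}\label{lem:MS}
There is $C=C(F)$ such that, for $0\le f\in\cnt1_c(\Omega)$ and $t\ge0$,
\[
 \int(f-t)^+\ud\mu\le C\,\mu(\{f>t\})^{1/k}\Bigl(\int\|\D f\,P_\tau\|\ud\mu+\int f\ud\lambda\Bigr).
\]
\end{lemma}

\begin{proof}
We use the following statement \cite[Theorem 1.1]{DGPR}. Let $\mathcal K$ be a compact convex set of
$m\times m$ matrices, all of rank at least $k$. Let $\nu$ be a finite measure which is absolutely
continuous with respect to $\HM^k$ on a Borel set $E$ with $\HM^k(E)<\infty$ and vanishes off $E$.
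If $X:E\to\mathcal K$ and the row-wise divergence of $X\nu$ is a finite measure, then
\[
 \nu(\R^m)\le C(\mathcal K)\,\HM^k(E)^{1/k}\,|\dv(X\nu)|(\R^m).
\]

Take for $\mathcal K$ the convex hull of the matrices $P_S^*$. If a convex combination $A$ of the
$P_S$ has image inside a $k$-plane $T$, then $\tr(AN_T)=0$, and \eqref{qec} forces $A=P_T$. So the
rank condition holds.

Let $\psi$ be smooth and zero on $(-\infty,t]$, with $0\le\psi'\le1$. Apply the statement to
$\nu=\psi(f)\mu$, $X=P_\tau^*$ and $E=\{f>t,\ \theta\ge1\}$. We have $\HM^k(E)\le C\mu(\{f>t\})$ and
\[
 \int\tr(P_\tau\D g)\ud\nu=\delta_FV(\psi(f)g)-\int\psi'(f)\,\D f(P_\tau g)\ud\mu ,
\]
which bounds the divergence. Now let $\psi(s)$ increase to $(s-t)^+$.
\end{proof}

\subsection*{Two analytic tools}

The next lemma is a variant of the strong constancy lemma of \cite{All86}, with a proof in the manner
of \cite{DDG}.

\begin{lemma}\label{lem:CZ}
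Suppose $U\subseteq\R^k$ is an open ball, $f_j\in\mathbf L_1(U)$ converge to $f$ as distributions,
$A<\infty$, $\ve_j\to0$, and
\[
 \Bigl|\int f_j\nabla\eta\ud\LM^k\Bigr|\le A\sup|\eta|+\ve_j\sup|\nabla\eta|\quad\text{for $\eta\in\test(U)$}.
\]
Then $f$ is a locally summable function and $f_j\to f$ in measure.
\end{lemma}

\begin{proof}
By the Hahn--Banach and Riesz theorems, $\nabla f_j=\alpha_j+\dv\beta_j$ in $U$, where $\alpha_j$ and
$\beta_j$ are vector and matrix valued measures of total variation at most $CA$ and $C\ve_j$. Extend
these measures by zero and fix a ball $U'\Subset U$. Mollifying at radii which tend to zero fast
enough, we may assume that $f_j$, $\alpha_j$, $\beta_j$ are smooth and that the equation holds in
$U'$. If $\Gamma$ is the fundamental solution of the Laplacian, then
\[
 f_j=\dv(\Gamma*\alpha_j)+\dv\dv(\Gamma*\beta_j)+H_j\quad\text{in $U'$},
\]
with $H_j$ harmonic. The first terms are precompact in $\mathbf L_1(U')$, since $\nabla\Gamma$ is
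locally summable. The second terms tend to zero as distributions, and also in measure by the weak
$(1,1)$ estimate for singular integrals. Along any subsequence for which the first terms converge,
$H_j$ therefore converges as a distribution, hence locally uniformly. The assertion follows.
\end{proof}

\begin{miniremark}\label{mr:elliptic}
Let $L$ range over a compact family of homogeneous second order operators with constant coefficients
and invertible symbols, acting on maps $\R^k\to\R^{m-k}$. The following standard estimates hold
uniformly for these operators and their formal adjoints $L^*$.
\begin{enumerate}[label=(E\arabic*)]
\item For $\eta\in\test(\R^k,\R^{m-k})$ we have $\|\D^2\eta\|_{\mathbf L_2}\le C\|L\eta\|_{\mathbf L_2}$. If
$\spt\eta\subseteq\U^k_1$, then $\|\eta\|_{\cnt2}\le C\|\eta\|_{W^{k+2,2}}\le C\|L\eta\|_{W^{k,2}}$.
\item Suppose a distribution $v$ in $\U^k_\rho$ satisfies $|v(\eta)|\le A\|\eta\|_{\cnt i}$ for all
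test functions $\eta$, and $Lv$ is smooth. Then $v$ is smooth and
$\|v\|_{\cnt j(\B^k_{\rho/2})}\le C_{i,j,\rho}\bigl(A+\|Lv\|_{\cnt j(\U^k_\rho)}\bigr)$.
\end{enumerate}
\end{miniremark}

\section{Linearising the first variation}

\begin{miniremark}
Given $T\in\G(m,k)$, write $P=P_T$, $Q=Q_T$, $N=N_T$, and let $J_T(S)$ be the Jacobian of $P|S$.
Define a bilinear form on $\End(\R^m)$ by
\[
 \fa_T(X,Y)=\tfrac{\mathrm d}{\mathrm dt}\big|_{t=0}\tr\bigl(P_{(1+tX)[T]}\,QYP\bigr).
\]
Its value depends only on $QXP$ and $QYP$. The map $T\mapsto\fa_T$ is continuous, and Lipschitzian if
$F$ is of class $\cnt{2,1}$.
\end{miniremark}

\begin{lemma}\label{lem:algebra}
There is a bounded nondecreasing function $\omega$ with $\omega(0^+)=0$ such that, for all
$S,T\in\G(m,k)$ and $e=\|S-T\|$:
\begin{enumerate}
\item $\|PP_SP-P\|+\|QP_SQ\|\le Ce^2$;
\item $|\tr(P_SQY)-\fa_T(P_S,Y)|\le\omega(e)\,e\,\|Y\|$ for $Y\in\End(\R^m)$;
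\item $PN=0$, and $\fa_T(X,NX)\ge c\|X\|^2$ whenever $X=QXP$;
\item $|F(S)-F(T)J_T(S)|\le Ce^2$.
\end{enumerate}
If $F$ is of class $\cnt{2,1}$, one may take $\omega(e)\le Ce$.
\end{lemma}

\begin{proof}
Idempotence gives $P(P_S-P)^2P=P-PP_SP$ and $Q(P_S-P)^2Q=QP_SQ$. This proves (1).

For the rest it suffices to consider $S$ near $T$. Then $S=(1+X)[T]$ with $X=QXP$, and $\|X\|$ is
comparable to $e$. As $P_S$ has image $S$, we have $QP_S=XP_S$. Hence $QP_SP=X+O(e^3)$ by (1). Also
$\tr(P_SQY)=\tr(P_SQYP)+O(e^2\|Y\|)$ by (1). Taylor's formula now gives (2).

Since $N=NQ$, we have $0\le\tr(P_SN)=\tr(QP_SN)=\tr(XN)+O(e^2)$. So $\tr(XN)=0$ for every $X=QXP$,
which means $PN=0$. Consequently
\[
 c\,e^2\le\tr(P_SN)=\tr(XP_SQN)=\tr\bigl(P_SQ(NX)P\bigr)=\fa_T(X,NX)+o(e^2),
\]
and (3) follows by homogeneity.

Finally, $1/J_T(S)$ is the Jacobian of $(1+X)|T$. By \ref{mr:P}, the derivative of the $\cnt2$
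function $X\mapsto F(S)/J_T(S)$ at $0$ is $X\mapsto F(T)\tr(PX)=0$. This proves (4).
\end{proof}

\begin{miniremark}\label{mr:L}
Let $T$ be the graph of a linear map $\R^k\to\R^{m-k}$ of norm at most $1/2$. Define an operator
$L_T$ on maps $\R^k\to\R^{m-k}$ by
\[
 \int L_Tv\bullet\eta\ud\LM^k=-\int\fa_T(\D v,\D\eta)\ud\LM^k\quad\text{for all test functions $\eta$}.
\]
Its symbol is invertible. To see this, let $\xi$ be a nonzero covector on $\R^k$ and
$0\ne u\in\R^{m-k}$. Then $X=Q(u\otimes\xi)P\ne0$. Since $Q$ maps $\R^{m-k}$ onto $\ker P$, there is
$\tilde u\in\R^{m-k}$ with $Q\tilde u=Nu$. By \ref{lem:algebra}(3),
$\fa_T(u\otimes\xi,\tilde u\otimes\xi)=\fa_T(X,NX)>0$. Thus \ref{mr:elliptic} applies to the operators
$L_T$.
\end{miniremark}

\begin{miniremark}\label{mr:z}
In the rest of this section $\B_4\subseteq\Omega$. To an affine map $\ell$ with $\|\ell\|\le1/2$ we
associate the graph $T$ of $\D\ell$ and
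\[
 z(x)=x''-\ell(x'),\qquad e(x)=\|\tau(x)-T\|,\qquad
 \hat\xi=(\xi,\D\ell\,\xi),\qquad p(x)\xi=\D z\bigl(P_{\tau(x)}\hat\xi\bigr)\quad\text{for $\xi\in\R^k$}.
\]
Since $\D z\,P=0$, we have $\|p\|+\|\D z\,P_\tau\|\le Ce$. Since $Q(0,\D z\,u)=Qu$ for all $u\in\R^m$,
we have $QpP=QP_\tau P$.

Let $\eta\in\test(\U^k_1)$, $\psi\in\test(\U^{m-k}_1)$ and $|\xi|=1$. The function $\eta(x')\psi(z)$ is
supported in $\B_2$. As $|P_\tau\hat\xi-\hat\xi|\le Ce$,
\begin{equation}\label{eq:hor}
 \Bigl|\delta_FV\bigl(\eta(x')\psi(z)\hat\xi\bigr)-\int\Bigl(\psi(z)\,\partial_\xi\eta(x')+\eta(x')\,\D\psi(z)\,p\xi\Bigr)\ud\mu\Bigr|
 \le C\int e\,|\psi(z)|\,|\nabla\eta(x')|\ud\mu .
\end{equation}
We fix $\chi\in\test(\U^{m-k}_1)$ with $0\le\chi\le1$ and $\chi=1$ on $\B^{m-k}_{1/2}$.
\end{miniremark}

\begin{lemma}\label{lem:lin}
For $\eta\in\test(\U^k_1,\R^{m-k})$,
\[
 \Bigl|\delta_FV\bigl(\chi(z)Q\eta(x')\bigr)+\int\chi(z)\,z\bullet L_T^*\eta(x')\ud\mu\Bigr|
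 \le C\|\eta\|_{\cnt2}\Bigl(\int_{\B_2}\bigl(\omega(e)+|z|\bigr)e\ud\mu+\int_{\B_2}|z|\ud\lambda\Bigr).
\]
\end{lemma}

\begin{proof}
The field $g=\chi(z)\eta(x')$ satisfies $\D g\,P=\chi(z)\D\eta\,P$. By \ref{lem:algebra}(2),
$\delta_FV(Qg)$ equals $\int\chi(z)\,\fa_T(p,\D\eta)\ud\mu$ up to an error of the stated size. Next
apply \eqref{eq:hor} with the components of $\chi(z)z$ in place of $\psi$. For $\varphi\in\test(\U^k_1)$
this gives
\[
 \Bigl\|\int\chi(z)\bigl(\varphi\,p+z\otimes\D\varphi\bigr)\ud\mu\Bigr\|
 \le C\|\varphi\|_{\cnt1}\Bigl(\int_{\B_2}|z|e\ud\mu+\int_{\B_2}|z|\ud\lambda\Bigr).
\]
Take for $\varphi$ the entries of $\D\eta$ and sum against the coefficients of $\fa_T$.
\end{proof}

\begin{remark}\label{rem:smooth}
Let $M$ be the graph of a $\cnt2$ map $f$, let $a\in M$ with $\|\D f(a')\|\le1/2$, and let
$T=\Tan(M,a)$. Then
\[
 \mcv(M,a)\bullet Q_Tu=L_Tf(a')\bullet u\quad\text{for $u\in\R^{m-k}$}.
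\]
Indeed, apply \ref{lem:lin} to $(M-a)/r$ with $\ell=\D f(a')$. On this manifold $e=O(r)$ and
$z=\frac r2\D^2f(a')(x',x')+o(r)$, and $\lambda(\B_2)=O(r)$. Divide by $r$ and let $r\to0$.
\end{remark}

Part (1) of the next lemma is the Caccioppoli inequality of \cite{All86,DT,JKL,KS26}. Part (2) uses a
truncation familiar from equations with measure data \cite{BG}; for isotropic varifolds compare
\cite[\S4]{San26}.

\begin{lemma}\label{lem:cacc}
\begin{enumerate}
\item We have $\int_{\B_3}e^2\ud\mu\le C\int_{\B_4}|z|^2\ud\mu+C\int_{\B_4}|z|\ud\lambda$.
\item Suppose $k=m-1$, $1<q\le2$, $t>0$, $\mu(\B_4)\le A$, $\lambda(\B_4)\le At$ and
$\int_{\B_4}|z|^q\ud\mu\le t^q$. Then $\int_{\B_3}e\ud\mu\le C_{A,q}\,t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in\test(\U_4)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\B_3$. We have $N\,\D z=N$, and
$\|P_\tau N\|\le Ce$ because $PN=0$. Testing with $\zeta^2Nz$ and using \eqref{qec}, we get
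\[
 c\int\zeta^2e^2\ud\mu\le C\int\zeta|\nabla\zeta|\,|z|\,e\ud\mu+\int\zeta^2|z|\ud\lambda .
\]
Young's inequality gives (1).

In (2) the function $z$ is scalar. Put $\Psi(s)=\int_0^s(t+|s_1|)^{-q}\ud s_1$, so that
$|\Psi|\le C_qt^{1-q}$. The derivative of $N\Psi(z)$ is $\Psi'(z)N$. Testing with $\zeta^2N\Psi(z)$
in the same way gives
\[
 \int\zeta^2\Psi'(z)e^2\ud\mu\le C\int_{\B_4}\frac{\Psi(z)^2}{\Psi'(z)}\ud\mu+C\int_{\B_4}|\Psi(z)|\ud\lambda\le C_{A,q}\,t^{2-q}.
\]
Since $\int_{\B_4}\Psi'(z)^{-1}\ud\mu\le C_{A,q}\,t^q$, the Cauchy--Schwarz inequality gives (2).
\end{proof}

\section{Decay of height and tilt}

\begin{miniremark}\label{mr:good}
Let $V_{a,r}$ be the image of $V$ under $x\mapsto(x-a)/r$, with associated measures $\mu_{a,r}$ and
$\lambda_{a,r}$. Its density is again at least $1$. In integrals against these measures, $\tau$, $z$
and $e$ refer to $V_{a,r}$.

We call a compact set $G\subseteq\{\theta\ge1\}$ \emph{good} if the following three conditions hold
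after a rotation of $\R^m$, applied to both $V$ and $F$.
\begin{enumerate}[label=(G\arabic*)]
\item The set $G$ lies in the graph $\Sigma$ of a $\cnt1$ map $\sigma:\R^k\to\R^{m-k}$ with
$\|\D\sigma\|\le1/4$. For $a\in G$, the plane $\tau(a)$ is the graph of $\ell_a=\D\sigma(a')$. The
functions $\theta$ and $h$ are continuous on $G$.
\item Put $\sigma_{a,r}(y)=(\sigma(a'+ry)-a'')/r$, and let $\Sigma_{a,r}$ be the image of $\LM^k$
under $y\mapsto(y,\sigma_{a,r}(y))$. Put $\vartheta(a)=F(\tau(a))\theta(a)\det(1+\ell_a^*\ell_a)^{1/2}$.
Then $|\mu_{a,r}-\vartheta(a)\Sigma_{a,r}|(\B_R)=o(1)$ for each $R$.
\item $|\delta_FV_{a,r}+r\,h(a)\mu_{a,r}|(\B_R)=o(r)$ for each $R$.
\end{enumerate}
Here $|\cdot|$ denotes total variation. \emph{Here and below, $o(\cdot)$ refers to $r\to0$ and is
uniform in $a\in G$.}

Countably many good sets cover $\mu$ almost all of $\Omega$. Indeed, countably many graphs $\Sigma$
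as in (G1) do so. By differentiation of measures \cite[2.9, 2.10.19]{Fed}, the limits in (G2) and
(G3) hold at $\mu$ almost every point of $\Sigma$. It remains to apply the theorems of Lusin and
Egorov.

We fix a good set $G$, and from now on constants may depend on it. Note that $\sigma_{a,r}\to\ell_a$
locally in $\cnt1$, uniformly in $a\in G$. For small $r$ we have $\mu_{a,r}(\B_R)\le CR^k$,
$\lambda_{a,r}(\B_R)\le CR^kr$, and
\begin{equation}\label{eq:affine}
 \|\ell\|\le C\int_{\B_1}|\ell(x')|\ud\mu_{a,r}\quad\text{for all affine $\ell$}.
\end{equation}
\end{miniremark}

\begin{lemma}\label{lem:blowup}
Suppose $a_j\to a$ in $G$, the positive numbers $r_j$ and $t_j$ tend to zero, and the affine maps
$\ell_j$ tend to $\ell_a$. Write $\mu_j=\mu_{a_j,r_j}$, $\lambda_j=\lambda_{a_j,r_j}$, define $z_j$,
$e_j$ from $\ell_j$ as in \ref{mr:z}, and put $Z_j=z_j/t_j$. Assume $\int_{\B_4}|Z_j|^q\ud\mu_j\le1$,
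where either
\[
 \text{(i)}\quad q=2,\ \ r_j=O(t_j^2),\qquad\text{or}\qquad
 \text{(ii)}\quad k=m-1,\ \ q=1+1/k,\ \ r_j=O(t_j).
\]
Then there are a subsequence and $u\in\mathbf L_q(\U_1^k,\R^{m-k})$ such that
\[
 \int_{\B_2}\Phi(x',Z_j)\ud\mu_j\to\vartheta(a)\int\Phi(y,u(y))\ud\LM^k(y)
\]
whenever $\Phi$ is continuous, $|\Phi(y,Z)|\le C(1+|Z|^q)$, and $\Phi(y,\cdot)=0$ for $y$ outside a
compact subset of $\U^k_1$.
\end{lemma}

\begin{proof}
By \ref{lem:cacc}, $\int_{\B_3}e_j\ud\mu_j=O(t_j)$ in both cases, and
$\int_{\B_3}e_j^2\ud\mu_j=O(t_j^2)$ in case (i).

Let $u_j(y)=Z_j(y,\sigma_{a_j,r_j}(y))$ for $y\in\U^k_1$, and let $\psi\in\test(\R^{m-k})$. Apply
\eqref{eq:hor} with $\psi(\cdot/t_j)$. The first variation and the term containing $\D\psi$ are
$O(1)\sup|\eta|$, and the right-hand side is $o(1)\sup|\nabla\eta|$. By (G2) it follows that
\[
 \Bigl|\int\psi(u_j)\nabla\eta\ud\LM^k\Bigr|\le O(1)\sup|\eta|+o(1)\sup|\nabla\eta| .
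\]
By \ref{lem:CZ}, the bounded sequence $\psi(u_j)$ is precompact in measure. By (G2) again,
$\limsup_j\LM^k\{|u_j|>K\}\le CK^{-q}$. Choosing for $\psi$ the components of $\chi(Z/i)Z$ for
$i=1,2,\dots$ and passing to a diagonal subsequence, we obtain $u_j\to u$ in measure. With (G2) this
gives the assertion for bounded $\Phi$, and hence $u\in\mathbf L_q$.

It remains to show that $\int_{\B_2\cap\{|Z_j|>K\}}|Z_j|^q\ud\mu_j\to0$ as $K\to\infty$, uniformly in
$j$. Take $\zeta\in\test(\U_3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\B_2$. Put
\[
 f_j=\zeta|Z_j|^2\ \text{ in case (i)},\qquad f_j=\zeta(1+|Z_j|^2)^{1/2}\ \text{ in case (ii)}.
\]
We have $\|\D Z_j\,P_\tau\|\le Ce_j/t_j$, and on $\B_3$ we have $|Z_j|\le C/t_j$. Hence in both cases
\[
 \int\|\D f_j\,P_\tau\|\ud\mu_j+\int f_j\ud\lambda_j=O(1).
\]
In case (i), \ref{lem:MS} gives $\int(f_j-K)^+\ud\mu_j\le CK^{-1/k}$. In case (ii) it gives
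\[
 K\mu_j(\{f_j>2K\})\le C\mu_j(\{f_j>K\})^{1/k}\le CK^{-q/k},
\]
which suffices because $1+q/k>q$.
\end{proof}

\begin{theorem}\label{thm:decay}
Define $z$ and $e$ from $\ell=\ell_a$. Then, for each $R$,
\[
 \int_{\B_R}\bigl(|z|^2+e^2\bigr)\ud\mu_{a,r}+\int_{\B_R}|z|\ud\lambda_{a,r}=o(r).
\]
\end{theorem}

\begin{proof}
Let $H(a,r)$ be the minimum of $\int_{\B_4}|x''-\ell(x')|^2\ud\mu_{a,r}$ over affine maps $\ell$,
attained at $\ell_{a,r}$. By (G2) and \eqref{eq:affine}, $H=o(1)$ and $\|\ell_{a,r}-\ell_a\|=o(1)$. We
claim that there is $0<\kappa<1/16$ such that, for each $\ve>0$,
\begin{equation}\label{eq:H}
 H(a,\kappa r)\le\kappa^{3/2}H(a,r)+\ve r\quad\text{for all $a\in G$ and all sufficiently small $r$}.
\end{equation}

Suppose this fails for given $\kappa$ and $\ve$ along sequences $a_j\to a$ and $r_j\to0$. Put
$t_j^2=H(a_j,r_j)$ and $\ell_j=\ell_{a_j,r_j}$. Since $H(a,\kappa r)\le\kappa^{-k-2}H(a,r)$, we have
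$r_j=O(t_j^2)$. So \ref{lem:blowup}(i) provides a limit $u$, and $\vartheta(a)\int|u|^2\ud\LM^k\le1$.

Apply \ref{lem:lin} to $V_{a_j,r_j}$ and divide by $t_j$. For each $\delta>0$,
\begin{equation}\label{eq:split}
 \omega(e)e\le\omega(\delta)e+C\delta^{-1}e^2 .
\end{equation}
As $\int_{\B_3}e_j^2\ud\mu_j$ and $\lambda_j(\B_3)$ are $O(t_j^2)$, the right-hand side and the first
variation term tend to zero. The factor $\chi(z_j)$ equals $1$ where $|Z_j|\le1/(2t_j)$, so it does
not affect the limit. Thus $L_{\tau(a)}u=0$ in $\U^k_1$.

By (E2), the first order Taylor polynomial $\ell$ of $u$ at $0$ satisfies
$\vartheta(a)|u-\ell|^2\le C\kappa^4$ on $\B^k_{8\kappa}$. Comparison with $\ell_j+t_j\ell$ gives
\[
 \limsup_j t_j^{-2}H(a_j,\kappa r_j)\le\kappa^{-k-2}\vartheta(a)\int_{\B^k_{8\kappa}}|u-\ell|^2\ud\LM^k\le C\kappa^2,
\]
where $C$ does not depend on $\kappa$ or $\ve$. This is a contradiction once $C\kappa^2<\kappa^{3/2}$,
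so \eqref{eq:H} holds.

Iterating \eqref{eq:H} gives $\limsup_{r\to0}\sup_{a\in G}H(a,r)/r\le C_\kappa\ve$. Hence $H=o(r)$.
By \eqref{eq:affine},
\[
 \|\D\ell_{a,r}-\D\ell_{a,r/2}\|+\bigl|\ell_{a,r}(0)-\tfrac12\ell_{a,r/2}(0)\bigr|=o(r^{1/2}).
\]
Summing over the radii $2^{-i}r$ yields $\|\ell_{a,r}-\ell_a\|=o(r^{1/2})$. Therefore
$\int_{\B_4}|z|^2\ud\mu_{a,r}=o(r)$. By (G3),
\[
 \int_{\B_4}|z|\ud\lambda_{a,r}\le Cr\int_{\B_4}|z|\ud\mu_{a,r}+o(r)=o(r).
\]
Now \ref{lem:cacc}(1) gives the assertion for $R=3$. The general case follows by scaling.
\end{proof}

\section{Perpendicularity of the mean curvature}

\begin{theorem}\label{thm:perp}
At every $a\in G$ the function $\theta$ is $(\|V\|,k)$ approximately differentiable, and
\[
 \ap\D\theta(a)\,\xi=\theta(a)\,h(a)\bullet\xi\quad\text{for $\xi\in\tau(a)$}.
\]
If $V$ is integral, then $h(a)\perp\tau(a)$.
\end{theorem}

\begin{proof}
Let $T=\tau(a)$, $P=P_T$, $Q=Q_T$ and $U=T\cap\U_1$, and let $z$, $e$ be as in \ref{thm:decay}. Choose
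$\chi_0\in\test(\U_1)$ with $0\le\chi_0\le1$ and $\chi_0=1$ near $0$. Define
\[
 n_r(y)=\sum_{x\in P^{-1}\{y\}}\chi_0(Qx)\,\theta(a+rx)\quad\text{for $y\in U$}.
\]
Given $\eta\in\test(U)$ and a unit vector $\xi\in T$, put $\zeta(x)=\eta(Px)\chi_0(Qx)$. This function
is supported in $\B_2$, and
\[
 \delta_FV_{a,r}(\zeta\xi)=\int\chi_0(Qx)\,\D\eta(Px)(PP_\tau\xi)\ud\mu_{a,r}
 +\int\eta(Px)\,\D\chi_0(Qx)(QP_\tau\xi)\ud\mu_{a,r}.
\]
Since $\D\chi_0$ vanishes near $0$, the second integrand is at most $C|z|e\sup|\eta|$. In the first
integral, replace $PP_\tau\xi$ by $\xi$ and $\mu_{a,r}$ by $F(T)J_T(\tau)\|V_{a,r}\|$. By
\ref{lem:algebra}(1) and (4), the error is at most $C\sup|\nabla\eta|\int_{\B_2}e^2\ud\mu_{a,r}$. By the
area formula, the new integral is $F(T)\int_Un_r\,\partial_\xi\eta\ud\HM^k$. On the other hand, (G2)
and (G3) give
\[
 \delta_FV_{a,r}(\zeta\xi)=-rF(T)\theta(a)\,(h(a)\bullet\xi)\int_U\eta\ud\HM^k+o(r)\sup|\eta| .
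\]
Combining these facts with \ref{thm:decay}, we see that for any constants $c_r$ the functions
\[
 f_r(y)=r^{-1}\bigl(n_r(y)-c_r\bigr)-\theta(a)\,h(a)\bullet y
\]
satisfy $|\int_Uf_r\nabla\eta\ud\HM^k|\le o(1)(\sup|\eta|+\sup|\nabla\eta|)$. Choose $c_r$ so that $f_r$
annihilates a fixed test function of integral one. Then $f_r\to0$ as distributions. By \ref{lem:CZ},
$f_r\to0$ in measure on $U$.

Near $a$, the manifold $\Sigma$ is a graph over $a+T$ in the direction of $\ker P$. Let
$\tilde\theta(y)$ be the value of $\theta$ at the point of this graph above $a+y$. Since $\theta\ge1$
wherever $\theta>0$, condition (G2) shows that
\[
 \HM^k\bigl(\B_2\cap\{x:a+rx\notin\Sigma,\ \theta(a+rx)>0\}\bigr)=o(1).
\]
Hence $n_r(y)=\tilde\theta(ry)$ outside a subset of $U$ of measure $o(1)$. It follows that
\[
 r^{-1}\bigl(\tilde\theta(ry)-c_r\bigr)\to\theta(a)\,h(a)\bullet y\quad\text{in measure on $U$}.
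\]
Comparing the radii $r$ and $r/2$ gives $c_r-c_{r/2}=o(r)$. By (G2), $\tilde\theta(r\,\cdot)\to\theta(a)$ in
measure, so $c_r\to\theta(a)$. Summing, we get $c_r=\theta(a)+o(r)$. In view of (G2), this is the
asserted approximate differentiability.

If $V$ is integral, then $\tilde\theta(r\,\cdot)$ is integer valued and tends to $\theta(a)$ in
measure. It therefore equals $\theta(a)$ outside a set of measure $o(1)$, and the derivative is zero.
\end{proof}

\section{Second order rectifiability and locality}

\begin{miniremark}\label{mr:setup}
For $a\in G$ write $L_a=L_{\tau(a)}$, and define $\bar h(a)\in\R^{m-k}$ by
\[
 \bar h(a)\bullet u=h(a)\bullet Q_{\tau(a)}u\quad\text{for $u\in\R^{m-k}$}.
\]
Both depend continuously on $a$. For $a\in G$ and small $r$ we choose an affine map $\ell$ and a
number $Y=Y(a,r)\ge1$, treating the two cases of \ref{main}(3) in parallel.
\begin{enumerate}[label=(\Alph*)]
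\item If $F$ is of class $\cnt{2,1}$, we take $\ell=\ell_a$ and $Y=1$.
\item Otherwise $k=m-1$. We put $q=1+1/k$, let $\ell$ minimise
$\int_{\B_4}|x''-\ell(x')|^q\ud\mu_{a,r}$, and take
\[
 Y=1+r^{-1}\Bigl(\int_{\B_4}|x''-\ell(x')|^q\ud\mu_{a,r}\Bigr)^{1/q}.
\]
\end{enumerate}
Let $T$, $z$, $e$ be associated to $\ell$, and put $\beta=\beta(a,r)=rY+\int_{\B_4}|z|\ud\mu_{a,r}$.
By \ref{thm:decay} and \eqref{eq:affine}, in both cases
\begin{equation}\label{eq:small}
 \|\ell-\ell_a\|+\beta=o(r^{1/2}),\qquad
 \int_{\B_4}\bigl(|z|^2+e^2\bigr)\ud\mu_{a,r}+\int_{\B_4}|z|\ud\lambda_{a,r}=o(r).
\end{equation}
Moreover,
\begin{equation}\label{eq:rem}
 \int_{\B_2}\omega(e)e\ud\mu_{a,r}=o(r)Y,\qquad
 \beta\,\|L_{T_1}-L_{T_2}\|=o(r)Y\quad\text{if $\|T_1-T_2\|=o(r^{1/2})$},
\end{equation}
where the norm of an operator is that of its coefficients. In case (A) this follows from
\eqref{eq:small}, because $\omega(e)\le Ce$ and $T\mapsto L_T$ is Lipschitzian. In case (B) we have
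$\beta\le CrY$, and $\int_{\B_3}e\ud\mu_{a,r}\le CrY$ by \ref{lem:cacc}(2). Then \eqref{eq:rem}
follows from \eqref{eq:split}, \eqref{eq:small} and the continuity of $T\mapsto L_T$.

Finally, there are numbers $\vartheta_{a,r}=\vartheta(a)+o(1)$ such that
\begin{equation}\label{eq:const}
 \Bigl|\int\chi(z)\eta(x')\ud\mu_{a,r}-\vartheta_{a,r}\int\eta\ud\LM^k\Bigr|\le o(r^{1/2})\|\eta\|_{\cnt2}
 \quad\text{for $\eta\in\test(\U^k_1)$}.
\end{equation}
To see this, fix $\eta_0\in\test(\U^k_1)$ of integral one and put
$\vartheta_{a,r}=\int\chi(z)\eta_0(x')\ud\mu_{a,r}$. Write $\eta=(\int\eta)\eta_0+\dv\Xi$ with
$\Xi\in\test(\U^k_1,\R^k)$ and $\|\Xi\|_{\cnt1}\le C\|\eta\|_{\cnt2}$. Then apply \eqref{eq:hor} with
$\psi=\chi$ to the components of $\Xi$, and use \eqref{eq:small}.
\end{miniremark}

\begin{lemma}\label{lem:approx}
For $a\in G$ and small $r$ there is a smooth map $v:\U^k_1\to\R^{m-k}$ such that
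$L_av=r\bar h(a)$, $\|v\|_{\cnt j(\B^k_{1/2})}\le C_j\beta$ for all $j$, and
\begin{equation}\label{eq:weak}
 \Bigl|\int\psi(x)\bullet\bigl(z-v(x')\bigr)\ud\mu_{a,r}\Bigr|\le o(r)Y\|\psi\|_{\cnt{k+2}}
\end{equation}
for all smooth $\psi:\R^m\to\R^{m-k}$ with compact support in $\B_4\cap\{x:|x'|<1/2\}$.
\end{lemma}

\begin{proof}
Define a distribution in $\U^k_1$ by
$\Lambda(\eta)=\vartheta_{a,r}^{-1}\int\chi(z)\,z\bullet\eta(x')\ud\mu_{a,r}$. Then
$|\Lambda(\eta)|\le C\beta\sup|\eta|$. By (G2) and (G3),
\[
 \delta_FV_{a,r}\bigl(\chi(z)Q_T\eta(x')\bigr)=-r\vartheta(a)\,\bar h(a)\bullet\int\eta\ud\LM^k+o(r)\sup|\eta| .
\]
We insert this in \ref{lem:lin}, estimate the right-hand side by \eqref{eq:small} and \eqref{eq:rem},
and replace $L_T$ by $L_a$ using \eqref{eq:rem}. Together with (E1), this gives
\[
 \Bigl|\Lambda(L_a^*\eta)-r\bar h(a)\bullet\int\eta\ud\LM^k\Bigr|\le o(r)Y\|\eta\|_{\cnt2}\le o(r)Y\|L_a^*\eta\|_{W^{k,2}} .
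\]
By the Hahn--Banach theorem there is a functional $\Lambda_1$ on $W^{k,2}_0(\U^k_1,\R^{m-k})$, of norm
at most $o(r)Y$, such that
\[
 \Lambda_1(L_a^*\eta)=\Lambda(L_a^*\eta)-r\bar h(a)\bullet\int\eta\ud\LM^k\quad\text{for all test functions $\eta$}.
\]
Then $v=\Lambda-\Lambda_1$ solves $L_av=r\bar h(a)$. Its smoothness and the bounds follow from (E2).

Let $\eta\in\test(\U^k_{1/2},\R^{m-k})$. Applying \eqref{eq:const} to $\eta\bullet v$, we obtain
\[
 \Bigl|\int\chi(z)\,\eta(x')\bullet(z-v(x'))\ud\mu_{a,r}\Bigr|
 \le\vartheta_{a,r}|\Lambda_1(\eta)|+o(r^{1/2})\beta\|\eta\|_{\cnt2}\le o(r)Y\|\eta\|_{\cnt{k+2}} .
\]
For general $\psi$ take $\eta(y)=\psi(y,\ell(y))$. Then
$|\psi(x)-\chi(z)\eta(x')|\le C|z|\,\|\psi\|_{\cnt1}$, and
$\int_{\B_4}|z|(|z|+\beta)\ud\mu_{a,r}=o(r)$ by \eqref{eq:small}. This proves \eqref{eq:weak}.
\end{proof}

We return to the original scale by setting
\[
 w_{a,r}(y)=a''+r\,(\ell+v)\bigl((y-a')/r\bigr)\quad\text{for $y\in\U(a',r)$}.
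\]

\begin{lemma}\label{lem:family}
There are $r_0>0$, $0<\kappa<1$ and a nondecreasing function $\ve$ with $\ve(0^+)=0$ such that the
following hold for $a\in G$ and $0<r\le r_0$.
\begin{enumerate}
\item We have $L_aw_{a,r}=\bar h(a)$ and $Y(a,r)\le C/r$. On $\B(a',r/2)$ we have
$|\D^j(w_{a,r}-a'')|\le Cr^{1-j}$ for $j=0,1,2$.
\item If $b\in G$, $|a'-b'|\le r/20$ and $r/2\le s\le2r$, then
\[
 |\D^j(w_{a,r}-w_{b,s})|\le\ve(r)\,r^{2-j}\,Y(a,4r)\quad\text{on $\B(a',r/10)$ for $j=0,1,2$}.
\]
\item $Y(a,\kappa r)\le\frac12Y(a,r)+C\bigl(1+|\D^2w_{a,r}(a')|\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \ref{lem:approx} and \eqref{eq:small}.

For (2), work in the coordinates of $V_{a,r}$. There $w_{a,r}$ becomes $\ell+v$, and $w_{b,s}$ becomes
$\tilde\ell+\tilde v$, where $\tilde\ell$ and $\tilde v$ are the rescaled maps belonging to $(b,s)$.
Put $\tilde Y=Y(a,r)+Y(b,s)$. Since $\B(b,4s)\subseteq\B(a,16r)$, we have $\tilde Y\le CY(a,4r)$.

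Since $\B(a,r)\subseteq\B(b,4s)$, the estimates \eqref{eq:small} and \eqref{eq:affine} give
$\|\ell-\tilde\ell\|=o(r^{1/2})$. Hence $\|\tau(a)-\tau(b)\|=o(r^{1/2})$, and
$\Delta=\ell+v-\tilde\ell-\tilde v$ satisfies $\|\Delta\|_{\cnt2(\B^k_{1/5})}=o(r^{1/2})$.

For $\eta\in\test(\U^k_{1/5},\R^{m-k})$, the function $\psi=\chi(z)\eta(x')$ is admissible in
\eqref{eq:weak} for $(a,r)$ and, after rescaling, for $(b,s)$. Subtract the two inequalities and
apply \eqref{eq:const} to $\eta\bullet\Delta$. This gives
\[
 \Bigl|\int\eta\bullet\Delta\ud\LM^k\Bigr|\le o(r)\tilde Y\|\eta\|_{\cnt{k+2}} .
\]
Furthermore, $L_a\Delta=r(\bar h(a)-\bar h(b))+(L_b-L_a)\tilde v$. By \eqref{eq:rem} and the uniform
continuity of $\bar h$, its norm in $\cnt2(\B^k_{1/5})$ is $o(r)\tilde Y$. Now (E2) gives
$\|\Delta\|_{\cnt2(\B^k_{1/10})}=o(r)\tilde Y$, which is (2).

Part (3) is trivial in case (A). In case (B) we first show that
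\begin{equation}\label{eq:strong}
 \int_{\B_{1/4}}|z-v(x')|^q\ud\mu_{a,r}=o(1)\,(rY)^q .
\end{equation}
Consider sequences $a_j\to a$ and $r_j\to0$, with corresponding maps $v_j$, and put
$t_j=r_jY(a_j,r_j)$. Along a subsequence, \ref{lem:blowup}(ii) provides a limit $u$. Since
$\beta\le CrY$, we may also assume that $v_j/t_j$ converges uniformly on $\B^k_{1/2}$. By
\eqref{eq:weak} its limit equals $u$ almost everywhere there. So \eqref{eq:strong} follows from
\ref{lem:blowup}.

Now let $\kappa\le1/16$. On $\B^k_{4\kappa}$, the map $v$ differs from its first order Taylor
polynomial at $0$ by at most $C\kappa^2|\D^2v(0)|+C\kappa^3rY$. Also $\D^2v(0)=r\D^2w_{a,r}(a')$. With
\eqref{eq:strong} we obtain
\[
 Y(a,\kappa r)\le1+C|\D^2w_{a,r}(a')|+\bigl(C\kappa+\kappa^{-2-k/q}\,o(1)\bigr)Y(a,r).
\]
Choose first $\kappa$ and then $r_0$ small.
\end{proof}

\begin{theorem}\label{thm:glue}
For each $a_0\in G$ there are $\rho>0$ and $f\in W^{2,2}(\U(a_0',2\rho),\R^{m-k})$ such that
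\[
 f(a')=a''\quad\text{and}\quad L_af(a')=\bar h(a)
\]
for $\HM^k$ almost all $a\in G$ with $|a'-a_0'|\le\rho$.
\end{theorem}

\begin{proof}
Let $\ve_0>0$ be a small number, to be fixed below. Choose $\rho$ so that $10^4\rho\le r_0$,
$\ve(10^4\rho)\le\ve_0$, and $\|L_a-L_{a_0}\|\le\ve_0$ whenever $a\in G$ and $|a'-a_0'|\le\rho$. Replace
$G$ by the set of these points $a$. Put $K=\{a':a\in G\}$ and $D_i=\U(a_0',i\rho)$. Let
$0<\delta<\rho$. Constants $C$ will be independent of $\ve_0$, $\rho$ and $\delta$. Constants $C_0$
will be independent of $\delta$.

\emph{Step 1: gluing.} Put $d(y)=\delta+\dist(y,K)$ and $\varrho=100\,d$. Choose a Borel map
$y\mapsto a(y)\in G$ with $|a(y)'-y|=\dist(y,K)$. By \cite[3.1.13]{Fed} there is a smooth partition of
unity $(\varphi_i)$ with bounded overlap such that
\[
 \spt\varphi_i\subseteq\B\bigl(y_i,d(y_i)/10\bigr),\qquad|\D^j\varphi_i|\le Cd(y_i)^{-j}\quad\text{for $j=0,1,2$}.
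\]
On $D_3$ define
\[
 f_\delta=\sum_i\varphi_i\,w_{a(y_i),\varrho(y_i)},\qquad
 Y^*(y)=\sup\{Y(a(y),s):\varrho(y)\le s\le r_0\}.
\]
The function $Y^*$ is Borel, because $Y$ is upper semicontinuous. It is bounded for fixed $\delta$,
by \ref{lem:family}(1). The same statement shows that $f_\delta$ has $\cnt2$ norm at most $C_0$ on
$D_3\smallsetminus D_2$, where $d\ge\rho$.

If $y\in D_3\cap\spt\varphi_i$, then $\varrho(y_i)/\varrho(y)\in[1/2,2]$ and
$|a(y_i)'-a(y)'|\le\varrho(y)/20$. So \ref{lem:family}(2) and the Leibniz rule give
\begin{equation}\label{eq:glue}
 \bigl|\D^jf_\delta(y)-(\D^jw_{a(y),\varrho(y)})(y)\bigr|\le C\ve(\varrho(y))\,\varrho(y)^{2-j}\,Y^*(y)\quad\text{for $j=0,1,2$}.
\end{equation}
In particular,
\begin{equation}\label{eq:pde}
 |L_{a(y)}f_\delta(y)-\bar h(a(y))|\le C\ve(\varrho(y))Y^*(y),\qquad
 |L_{a_0}f_\delta|\le C+C\ve_0\bigl(|\D^2f_\delta|+Y^*\bigr).
\end{equation}

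\emph{Step 2: the bound for $Y^*$.} Let $a\in G$, $100\delta\le r\le100\rho$ and
$W=\U(a',r/100)\subseteq D_2$. We claim that
\begin{equation}\label{eq:chain}
 |f_\delta-w_{a,r}|\le C\ve_0r^2Y^*\quad\text{on $W$}.
\end{equation}
For $y\in W$ we have $\varrho(y)\le2r$. Put $s_i=2^i\varrho(y)$, and let $I\ge0$ be the first index with
$s_I\ge r/2$. Then $s_I\le2r$ and $|a(y)'-a'|\le r/50\le s_I/20$. At the point $y$, compare $f_\delta$
with $w_{a(y),s_0}$ by \eqref{eq:glue}. Then use \ref{lem:family}(2) to compare $w_{a(y),s_i}$ with
$w_{a(y),s_{i+1}}$ for $i<I$, and $w_{a(y),s_I}$ with $w_{a,r}$. The errors add up to at most
$C\ve_0Y^*(y)\sum_{i\le I}s_i^2$, which proves \eqref{eq:chain}.

By Poincar\'e's inequality, $f_\delta$ is within $Cr^2\int_W|\D^2f_\delta|$ of an affine map in
$\mathbf L_1(W)$. Apply (E2), rescaled, to the difference of $w_{a,r}$ and this affine map. With
\eqref{eq:chain} we get
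\begin{equation}\label{eq:hess}
 |\D^2w_{a,r}(a')|\le C+Cr^{-k}\int_W\bigl(|\D^2f_\delta|+\ve_0Y^*\bigr)\ud\LM^k .
\end{equation}

Let $\mathcal M$ be the uncentred Hardy--Littlewood maximal function of
$\mathbf 1_{D_2}(|\D^2f_\delta|+\ve_0Y^*)$. Fix $y\in D_2$ and $\varrho(y)\le s\le r_0$. If
$s>100\kappa\rho$, then $Y(a(y),s)\le C_0$. Otherwise $r=s/\kappa$ lies in $[\varrho(y),100\rho]$, and
$y\in\U(a(y)',r/100)$. Then \ref{lem:family}(3) and \eqref{eq:hess} give
\[
 Y(a(y),s)\le\tfrac12Y^*(y)+C+C\mathcal M(y).
\]
Hence $Y^*\le C_0+C\mathcal M$ on $D_2$. If $\ve_0$ is small, the maximal theorem yields
\begin{equation}\label{eq:Y}
 \|Y^*\|_{\mathbf L_2(D_2)}\le C_0+C\|\D^2f_\delta\|_{\mathbf L_2(D_2)} .
\end{equation}

\emph{Step 3: the limit.} Take $\zeta\in\test(D_3)$ with $\zeta=1$ on $D_2$. By (E1), \eqref{eq:pde} and
\eqref{eq:Y},
\[
 \|\D^2(\zeta f_\delta)\|_{\mathbf L_2}\le C_0+C\|L_{a_0}f_\delta\|_{\mathbf L_2(D_2)}
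 \le C_0+C\ve_0\|\D^2f_\delta\|_{\mathbf L_2(D_2)} .
\]
Fix $\ve_0$ so small that the last term can be absorbed. Then $f_\delta$ is bounded in $W^{2,2}(D_2)$
and $Y^*$ is bounded in $\mathbf L_2(D_2)$, uniformly in $\delta$. Let $f$ be a weak limit of $f_\delta$
along a sequence $\delta\to0$.

On $K$ we have $\varrho=100\delta$ and $a(y)'=y$. By \eqref{eq:glue} and \ref{lem:family}(1),
$f_\delta\to a(\cdot)''$ in $\mathbf L_2(K)$. By \eqref{eq:pde}, $L_{a(\cdot)}f_\delta\to\bar h(a(\cdot))$ in
$\mathbf L_2(K)$. The coefficients of $L_{a(\cdot)}$ on $K$ are bounded and independent of $\delta$, so both
relations pass to the weak limit.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By \ref{mr:good} it suffices to prove the assertions at almost all points of a good set $G$. Parts (1)
and (2) are then contained in \ref{thm:decay} and \ref{thm:perp}.

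For (3) we may assume, by compactness, that the conclusion of \ref{thm:glue} holds on all of $G$ with
a single map $f$. A $W^{2,2}$ map agrees with $\cnt2$ maps outside sets of arbitrarily small measure;
see \cite{CZ} or \cite[\S3.10]{Zie}. So countably many $\cnt2$ graphs cover $\HM^k$ almost all of $G$.

Let $M$ be a $k$-dimensional $\cnt2$ submanifold. At $\HM^k$ almost all $a\in G\cap M$ we have
$\Tan(M,a)=\tau(a)$, and near such a point $M$ is the graph of a $\cnt2$ map $f_M$. The first and
second derivatives of $f$ and $f_M$ agree almost everywhere on $\{f=f_M\}$. By \ref{thm:glue} and
\ref{rem:smooth}, at $\HM^k$ almost all $a\in G\cap M$ we therefore have
\[
 h(a)\bullet Q_{\tau(a)}u=L_af_M(a')\bullet u=\mcv(M,a)\bullet Q_{\tau(a)}u\quad\text{for $u\in\R^{m-k}$}.
\]
The outer terms are unchanged if an element of $\tau(a)$ is added to $u$, so they agree for all
$u\in\R^m$. Part (2), applied to $V$ and locally to the unit density varifold of $M$, gives almost
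everywhere
\[
 h(a)\bullet P_{\tau(a)}u=\ap\D(\log\theta)(a)(P_{\tau(a)}u),\qquad\mcv(M,a)\bullet P_{\tau(a)}u=0 .
\]
Adding the identities for $Q_{\tau(a)}u$ and $P_{\tau(a)}u$ proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:hyp}]
By \ref{mr:norm}, Theorem \ref{main} applies with $k=n$ and $m=n+1$.
\end{proof}

\begin{remark}\label{rem:example}
Multiplying $V$ by a constant shows that any locally uniform positive lower bound on the density
suffices in \ref{main}. Without such a bound locality fails, already for stationary varifolds and
the length integrand in $\R^2$.

Choose a locally finite subset $Z$ of the open set $\{|x|>1\}$ with
$\dist(x,Z)\le\frac12\min\{1,|x|-1\}$ for $|x|>1$. Put
\[
 u(x)=\max\bigl\{0,\ |x|^2-1-\dist(x,Z)^2\bigr\}.
\]
This is a supremum of affine functions, hence convex, and it vanishes exactly on the closed unit
disc. Outside the disc, the Voronoi cells of $Z$ are locally finite, and $\nabla u=2b$ on the cell of
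$b\in Z$. So $\D^2u$ consists of the jumps of $\nabla u$ across the edges of these cells and across
the unit circle, where the jump is $2x$.

The cofactor matrix of $\D^2u$ thus equals $\tau_\natural\|V\|$ for a rectifiable $1$-varifold $V$ which
has density $2$ almost everywhere on the circle. That matrix is divergence free, so $V$ is
stationary. But the circle has nonzero curvature.
\end{remark}

\end{document}
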